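\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\e}{\mathrm{e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{}[lemma]
\newtheorem{corollary}{Corollary}[section]

\title{On the number of matroids of given rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the logarithm of the number of rank-$r$ matroids on $n$ elements, up to a factor $1+o(1)$, for every growing $r=o(n)$. There is a sharp transition at $r=(\ln n)^2/(2\ln 2)$. Below it the count is matched by a random greedy construction, and above it by the subsets of a single error-correcting code. The idea that locates the transition also shows that there are $2^{2^{n/2+O(\log n)}}$ perfect binary codes of length $n=2^k-1$. Finally, we prove the conjecture of Mayhew, Newman, Welsh and Whittle on the rank of a typical matroid for a set of $n$ of lower logarithmic density at least one half.
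\end{abstract}
\maketitle

\section{Introduction}

The \emph{Johnson graph} $J(n,r)$ has as its vertices the $r$-subsets of $[n]=\{1,\dotsc,n\}$, two of which are adjacent if they have $r-1$ elements in common. When $0<r<n$, every stable set of $J(n,r)$ is the set of nonbases of a rank-$r$ matroid on $[n]$, and the matroids that arise in this way are called \emph{sparse paving}. Write $m(n,r)$ for the number of rank-$r$ matroids on $[n]$, and $s(n,r)$ for the number of these that are sparse paving.

There is an easy way to produce many matroids, due to Knuth~\cite{Knuth} and sharpened by Graham and Sloane~\cite{GS}. Adjacent $r$-sets have different sums modulo $n$, so $J(n,r)$ has a stable set of size at least $\frac1n\binom nr$. All of its subsets are stable, and hence
\begin{equation}\label{eq:GS}
	\ln m(n,r)\ge\ln s(n,r)\ge\frac{\ln2}{n}\binom nr.
\end{equation}
For biased graphs, which describe the coextensions of graphic matroids, Nelson and van der Pol~\cite{NvdP} proved that the analogous construction has the right logarithm asymptotically. We ask for which ranks this is true of matroids, and what happens when it is not. Our main theorem answers both questions for sublinear ranks.

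\begin{theorem}\label{main}
	If $r\to\infty$ and $r=o(n)$, then
	\[\ln m(n,r)=(1+o(1))\,\frac1n\binom nr\max\left\{\ln n-r\bigl(1-n^{-1/r}\bigr),\ \ln2\right\}.\]
\end{theorem}

The first term in the maximum is asymptotic to $\ln n$ when $r\ll\ln n$, and to $(\ln n)^2/(2r)$ when $r\gg\ln n$. Thus, among sublinear ranks, \eqref{eq:GS} is asymptotically tight precisely when $r\ge(1-o(1))(\ln n)^2/(2\ln2)$. By duality, the theorem also covers sublinear coranks.

For fixed $r\ge3$, the same formula is a theorem of Pendavingh and van der Pol~\cite{PvdP17}; finer estimates for fixed rank appear in~\cite{HPvdP,KSS,Lee}. Bennett and Frieze~\cite{BF} allow the rank to grow slowly. When $r\gg(\ln n)^2$, the formula for $s(n,r)$ can be read off from the bound on stable sets of Bansal, Pendavingh and van der Pol~\cite{BPvdP15}.

Our proof has the same outline as that in~\cite{NvdP}: we count stable sets using containers, and then reduce the general problem to this one. However, the container method pays first for a fingerprint and then for a subset of the container, so it gives the \emph{sum} of the two terms in Theorem~\ref{main}. To obtain their maximum, we must show that there are few essentially different dense stable sets. We do so by revealing a stable set along a random sweep of the graph. A vertex with many neighbours in the stable set almost certainly has one that was revealed earlier, and so can be discarded at no cost. Random lexicographic orders were used by Linial and Luria~\cite{LL} to count Latin hypercubes, and the mechanism also resembles spatial coupling in coding theory.

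The same idea applies to an old problem about perfect codes. A \emph{perfect code} of length $\ell$ is a subset of $\bF_2^\ell$ such that each vector is within Hamming distance $1$ of exactly one of its members. Write $P(\ell)$ for the number of such codes; it is nonzero only if $\ell+1$ is a power of two.

\begin{theorem}\label{perfect}
	If $n\ge4$ is a power of two, then $\frac1n2^{n/2}\le\log_2P(n-1)\le n2^{n/2}$.
\end{theorem}

The lower bound was proved by Vasil'ev~\cite{Vas} in 1962, and has since been improved only in lower-order terms~\cite{KA}. The best earlier upper bound on $\log_2P(n-1)$ that we know of, due to Avgustinovich~\cite{Avg}, has the form $2^{n-\Theta(\log n)}$.

We do not determine the asymptotics of $\ln m(n,r)$ when $r$ is proportional to $n$, which is the range that contains almost all matroids. We can, however, say more about where in this range they lie. Mayhew, Newman, Welsh and Whittle~\cite{MNWW} conjectured that almost all matroids on $[n]$ have rank $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$, and it is shown in~\cite{PvdP15} that almost all have rank $n/2+O(\sqrt n)$.

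\begin{theorem}\label{rank}
	There are integers $d_n\ge0$ such that the proportion of matroids on $[n]$ with rank between $\lfloor n/2\rfloor-d_n$ and $\lceil n/2\rceil+d_n$ tends to $1$, while
	\[\sum_{n\le x}d_n=O(x)\qquad\text{and}\qquad\sum_{n\le x,\ d_n\ne0}\frac1n\le\frac12\ln x+O(1).\]
\end{theorem}

So the error term is bounded on average, and the conjecture holds along a set of $n$ of lower logarithmic density at least $\frac12$.

\section{The Johnson graph}

In this section and the next two, $n$ is large and $3\le r\le n/2$. We call the $(r-1)$-subsets of $[n]$ \emph{faces}. Each vertex of $J(n,r)$ has $r$ faces. Adjacent vertices share exactly one face, nonadjacent vertices share none, and two distinct faces lie in at most one vertex. Define
\begin{gather*}
	N=\binom nr,\qquad F=\frac{N}{n-r+1}=\frac1r\binom n{r-1},\\
	\theta=1-n^{-1/r},\qquad\Lambda=\ln n-r\theta,\qquad\cE=\theta\ln r+\frac{\ln n}{r}.
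\end{gather*}
Note that $F\ge r$, and that $F\sim N/n$ when $r=o(n)$. The quantity $\cE$ is an error term. We often use the fact that a $v$-element set has at most $(\e v/t)^t$ subsets of size at most $t$, for all real $0<t\le v$. Entropy is denoted by $H$ and taken to base $\e$.

Let $\lambda(x)=\max\{0,\ln n+r\ln(1-x)\}$ for $0\le x<1$, and let $\lambda(1)=0$.

\begin{lemma}\label{estimates}
	$\Lambda=\int_0^1\lambda(x)\,dx$ and $\frac12\theta\ln n\le\Lambda\le\theta\ln n$. If $r\to\infty$, then $\cE=o(\Lambda+1)$.
\end{lemma}
\begin{proof}
	On $[0,\theta]$ the function $\lambda$ is concave and decreases from $\ln n$ to $0$, and it vanishes on $[\theta,1]$. Integration gives the identity, and concavity gives the bounds. We also have
	\begin{equation}\label{eq:theta}
		\frac12\min\left\{1,\frac{\ln n}r\right\}\le\theta\le\frac{\ln n}{r}.
	\end{equation}
	If $r>(\ln n)^3$, then $\cE=O((\ln n)^2/r)=o(1)$. Otherwise $\theta\ln r=o(\theta\ln n)=o(\Lambda)$, and $(\ln n)/r\le2\Lambda/(\theta r)=o(\Lambda)$ because $\theta r\to\infty$.
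\end{proof}

We now construct many stable sets when $r$ is small. The construction is R\"odl's nibble~\cite{Rodl}, run for a growing value of $r$.

\begin{lemma}\label{nibble}
	If $r\le(\ln n)^3$, then $\ln s(n,r)\ge(1-o(1))\Lambda N/n$.
\end{lemma}
\begin{proof}
	Fix $0<\epsilon<\frac14$. Let $\gamma=\epsilon/r$, $\sigma=1-\gamma$ and $\delta=n^{-\epsilon/4}$, and set
	\[\Delta_i=n\sigma^{(r-1)i}(1+\delta)^i.\]
	Let $t$ be the largest integer with $n\sigma^{rt}\ge n^\epsilon$. Then $t\le(\ln n)/\epsilon$, and $\Delta_i\ge n\sigma^{ri}\ge n^\epsilon$ for $0\le i\le t$. Note that $\sigma^r\ge1-\epsilon$.

	The \emph{degree} of a face in a set of vertices is the number of those vertices that contain it. We define random sets $A_0\supseteq A_1\supseteq\dotsb$ of vertices so that all degrees in $A_i$ are at most $\Delta_i$, starting with the set $A_0$ of all vertices.

	Given $A_i$, where $i\le t$, select each of its members independently with probability $p=\gamma/\Delta_i$. Let $M_i$ be the set of selected vertices that have no selected neighbour. For each face, of degree $d$ in $A_i$, toss an independent coin that succeeds with probability $\sigma(1-p)^{-d}$; this is at most $1$, since $(1-p)^d\ge1-pd\ge\sigma$. The face \emph{survives} if its coin succeeds and it lies in no selected vertex. Let $A_i'$ consist of the members of $A_i$ whose faces all survive. Obtain $A_{i+1}$ from $A_i'$ by deleting every vertex that has a face of degree more than $\Delta_{i+1}$ in $A_i'$. The sets $M_0,\dotsc,M_t$ are disjoint, and their union $I$ is stable.

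	\begin{claim}\label{claim:Mi}
		$\bE|M_i|\ge(1-\epsilon-o(1))\gamma\sigma^iN/n$, uniformly for $0\le i\le t$.
	\end{claim}
	\begin{proof}[Proof of claim]
		Condition on $A_i$, and write $\Delta=\Delta_i$. All the faces in a set $U$ survive with probability $\sigma^{|U|}(1-p)^{-\kappa}$, where $\kappa$ is the sum of their degrees minus the number of members of $A_i$ with a face in $U$. Since two faces lie in at most one vertex, $0\le\kappa\le\binom{|U|}2$. When $|U|\le3r$, this probability is therefore at least $\sigma^{|U|}$ and at most $\sigma^{|U|}(1+O(r/\Delta))$.

		Let $Y$ be a face of some $X\in A_i$, and condition on $X\in A_i'$. Distinct vertices containing $Y$ share no other face. So each other member of $A_i$ containing $Y$ lies in $A_i'$ with probability $\sigma^{r-1}(1+O(r/\Delta))$, and each pair of them does so with probability $\sigma^{2r-2}(1+O(r/\Delta))$. The degree of $Y$ in $A_i'$ thus has mean at most $\sigma^{r-1}\Delta+O(r)$ and variance $O(r\Delta)$. By Chebyshev's inequality, it exceeds $\Delta_{i+1}$ with probability $O(r/(\delta^2\Delta))$. Summing over the faces of $X$, we see that $X$ is deleted with probability $O(r^2n^{-\epsilon/2})$, which is at most $\delta$.

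		By induction, $\bE|A_i|\ge N\sigma^{ri}(1-\delta)^i$. Each member of $A_i$ lies in $M_i$ with probability at least $p(1-pr\Delta)=(1-\epsilon)\gamma/\Delta$. The claim follows because $\delta t=o(1)$.
	\end{proof}

	Given the outcome of all earlier rounds, $M_i$ takes any particular value $M$ with probability at most $\Delta_i^{-|M|}$. By the chain rule, $H(M_0,\dotsc,M_t)\ge\sum_i\bE|M_i|\ln\Delta_i$. Each value of $I$ arises from at most $(t+1)^{|I|}$ sequences $(M_i)$, and $\ln(t+1)=o(\ln\Delta_i)$. Using~\ref{claim:Mi}, we get
	\begin{align*}
		\ln s(n,r)\ge H(I)&\ge\sum_{i=0}^t\bE|M_i|\bigl(\ln\Delta_i-\ln(t+1)\bigr)\\
		&\ge(1-\epsilon-o(1))\frac Nn\sum_{i=0}^t\gamma\sigma^i\ln(n\sigma^{ri}).
	\end{align*}
	Put $x_i=1-\sigma^i$. The last sum equals $\sum_{i\le t}(x_{i+1}-x_i)\lambda(x_i)$, so it is at least $\int_0^{x_{t+1}}\lambda$. Since $\lambda(x_{t+1})<\epsilon\ln n$, this integral is at least $\Lambda-\epsilon\theta\ln n\ge(1-2\epsilon)\Lambda$. As $\epsilon$ is arbitrary, the lemma follows.
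\end{proof}

\section{Sparse paving matroids}

This section establishes the sparse paving case of Theorem~\ref{main}.

\begin{theorem}\label{sparse}
	If $r\to\infty$ and $r=o(n)$, then $\ln s(n,r)\sim F\max\{\Lambda,\ln2\}$.
\end{theorem}

We use the algorithm of Kleitman and Winston~\cite{KW}, which was applied to Johnson graphs in~\cite{BPvdP15}. Fix a set $G$ of vertices of $J(n,r)$, and a linear order with which to break ties. Given a stable set $I\subseteq G$, start with $A=G$, and perform the following \emph{step} for as long as $|A|>(1+\frac1n)F$. Take a vertex $X$ of maximum degree in the subgraph induced by $A$. If $X\in I$, then \emph{select} $X$, and delete it and its neighbours from $A$. Otherwise, delete only $X$.

The set $S$ of all selected vertices is the \emph{fingerprint} of $I$. The whole run is determined by $S$. In particular, so is the final value $A(S)$ of $A$, and we have $S\subseteq I\subseteq S\cup A(S)$.

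Let $\phi\colon[0,1]\to[0,\ln n]$ be nonincreasing. Call a fingerprint \emph{$\phi$-bounded} if, at the start of every step of its run, $|A|\le rF\e^{\phi(j/F)}$, where $j$ is the number of vertices selected so far. (We will see that $j<F$.)

\begin{lemma}\label{containers}
	Every fingerprint is $\lambda$-bounded. For each $\phi$, the number of $\phi$-bounded fingerprints is at most $\exp\bigl(F\int_0^1\phi+O(F\cE)\bigr)$.
\end{lemma}
\begin{proof}
	Consider the start of a step, and let $a_Y$ be the degree of the face $Y$ in $A$. The subgraph induced by $A$ has average degree
	\begin{equation}\label{eq:degree}
		\frac1{|A|}\sum_Ya_Y^2-r.
	\end{equation}
	The selected vertices have $rj$ distinct faces, none of which lies in a member of $A$. This leaves $r(F-j)$ faces, so $j<F$. Let $u=|A|-(F-j)$, and note that $u>F/n$. As $\sum_Ya_Y=r|A|$, the Cauchy--Schwarz inequality shows that \eqref{eq:degree} is at least $ru/(F-j)$.

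	No step increases $u$, and a step that selects a vertex replaces $u$ by at most $u(1-\frac r{F-j})$. If another step follows, this is positive, so $F-j>r$ and it is at most $u(1-\frac1{F-j})^r$. By induction, at the start of every step we have
	\[F/n<u\le N(1-j/F)^r\le nF(1-j/F)^r.\]
	Hence $|A|\le F+u\le2F\e^{\lambda(j/F)}$, which gives the first statement. We also obtain $j/F<1-n^{-2/r}\le2\theta$.

	For the second statement, let $b=\lceil F/r\rceil\le2F/r$. Divide a $\phi$-bounded fingerprint, in order of selection, into batches $S_0,S_1,\dotsc$ of size $b$, the last of which may be smaller. Only the indices $i$ with $ib<\min\{1,2\theta\}F$ are needed. The batches before $S_i$ determine the run up to the moment at which $ib$ vertices have been selected. If the run continues past this moment, then $S_i$ is a subset of the current set $A$, which has size at most $rF\e^{\phi(ib/F)}$. There are thus at most $(\e r^2\e^{\phi(ib/F)})^b$ choices for $S_i$. Since $\phi$ is nonincreasing, the logarithm of the total number of choices is at most
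	\[(2\theta F+b)\ln(\e r^2)+b\phi(0)+F\int_0^1\phi=F\int_0^1\phi+O(F\cE).\qedhere\]
\end{proof}

Let $G$ be the set of all vertices. Choosing first $S$ and then a subset of $A(S)$ gives the following.

\begin{corollary}\label{sum}
	$\ln s(n,r)\le F\bigl(\Lambda+\ln2+O(\cE)\bigr)$ for all $3\le r\le n/2$.
\end{corollary}

This suffices unless $r$ has order $(\ln n)^2$. In that range, we first count stable sets under an extra hypothesis, which forces the fingerprint and the container to compete for faces. Put $\mu(n,r)=\max\{(\ln n)^2/(2r),\ln2\}$.

\begin{lemma}\label{tradeoff}
	Let $0<c_1<c_2$ be constants, and suppose that $c_1\le r/(\ln n)^2\le c_2$. Let $G$ be a set of vertices of $J(n,r)$, and let $\cI$ be the collection of stable sets $I\subseteq G$ such that every vertex in $G$ has at most $r^{3/4}$ neighbours in $I$. Then $\ln|\cI|\le F(\mu(n,r)+o(1))$, uniformly in $r$ and $G$.
\end{lemma}
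\begin{proof}
	Fix $0<\eta<\frac12$, and let $\xi=r^{-1/4}/\eta=o(1)$. Let $S$ be the fingerprint of some member of $\cI$, and let $\cI_S$ be the collection of members of $\cI$ with this fingerprint. Let $T$ be the set of vertices in $A(S)$ that belong to at least $\eta|\cI_S|$ members of $\cI_S$. Write $|T|=\alpha F$, so $\alpha\le1+\frac1n$. By subadditivity of entropy,
	\begin{equation}\label{eq:IS}
		\ln|\cI_S|\le\alpha F\ln2+2Fh(\eta),
	\end{equation}
	where $h(\eta)=-\eta\ln\eta-(1-\eta)\ln(1-\eta)$. Let $c=1-\alpha+\eta$, so that $\eta/2\le c\le2$.

	\begin{claim}\label{claim:fast}
		$S$ is $\phi$-bounded, where $\phi(x)=\max\{0,\ln n-rx/c\}$.
	\end{claim}
	\begin{proof}[Proof of claim]
		Averaging over $\cI_S$ shows that each vertex in $G$ has at most $r^{3/4}/\eta=\xi r$ neighbours in $T$. Call a face \emph{free} if it lies in no member of $T$. Each vertex in $G-T$ has at least $(1-\xi)r$ free faces. Each vertex in $T$ has at least $(1-\xi)r$ faces that lie in no other member of $T$, so the number of free faces is at most
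		\[rF-(1-\xi)r\alpha F\le rF(c-\eta/2).\]

		Consider a step at which $|A|>rF$. Then $|A-T|\ge(1-2/r)|A|$, so the sum of $a_Y$ over the free faces is at least $(1-\xi)(1-2/r)r|A|$. By the Cauchy--Schwarz inequality, the average degree~\eqref{eq:degree} is at least
		\[\frac{r|A|}{F}\left(\frac{(1-\xi)^2(1-2/r)^2}{c-\eta/2}-\frac1r\right)\ge\frac{r|A|}{cF}\]
		for large $n$. Selecting a vertex at such a step therefore multiplies $|A|$ by at most $\e^{-r/(cF)}$. So $|A|\le\max\{rF,\,nF\e^{-rj/(cF)}\}$ at the start of every step, as required.
	\end{proof}

	The function $\phi$ depends only on $|T|$, and its integral is at most $c(\ln n)^2/(2r)$. Also $\cE=o(1)$ in this range. We combine \ref{claim:fast}, Lemma~\ref{containers} and \eqref{eq:IS}, and sum over the at most $2F+1$ values of $|T|$, to get
	\[\frac{\ln|\cI|}F\le\max_{0\le\alpha\le1+1/n}\left((1-\alpha+\eta)\frac{(\ln n)^2}{2r}+\alpha\ln2\right)+2h(\eta)+o(1).\]
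	The right side is at most $\mu(n,r)+\eta/(2c_1)+2h(\eta)+o(1)$, and $\eta$ is arbitrary.
\end{proof}

The sweep supplies the extra hypothesis at negligible cost.

\begin{lemma}\label{sweep}
	If $r=\Theta((\ln n)^2)$, then $\ln s(n,r)\le F(\mu(n,r)+o(1))$.
\end{lemma}
\begin{proof}
	Fix $0<\beta<\frac14$, and let $K=(r/2)^{3/4}$, so $K/\ln n\to\infty$. Let $I$ be a stable set. Given $B\subseteq[n]$, say that a vertex $X'$ is \emph{lower} than a vertex $X$ if $|X'\cap B|<|X\cap B|$. Call $X$ \emph{exceptional} if either
	\begin{itemize}
		\item $|X\cap B|>2\beta r$, or
		\item $X$ has more than $K$ neighbours in $I$, and none of them is lower than $X$.
	\end{itemize}

	\begin{claim}\label{claim:B}
		There is a set $B$ with $|B|\le2\beta n$ for which at most $N/n^2$ vertices are exceptional.
	\end{claim}
	\begin{proof}[Proof of claim]
		Put each element in $B$ independently with probability $\beta$. Fix a vertex $X$, and let $X-y_i+x_i$, for $1\le i\le k$, be its neighbours in $I$. Since $I$ is stable, the $2k$ elements $x_i,y_i$ are distinct. These neighbours are therefore lower than $X$ independently, each with probability $\beta(1-\beta)\ge\beta/2$. Together with Chernoff's bound, this shows that $X$ is exceptional with probability at most $\e^{-\beta r/3}+\e^{-\beta K/2}\le n^{-3}$. By Markov's inequality, the number of exceptional vertices exceeds $N/n^2$ with probability at most $1/n$. Also $|B|\le2\beta n$ with probability tending to $1$.
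	\end{proof}

	Choose $B$ as in~\ref{claim:B}, and let $E$ be the set of exceptional vertices. We begin our description of $I$ by specifying $B$, $E$ and $I\cap E$. The number of choices is at most $2^n(2\e n^2)^{N/n^2}=\e^{o(F)}$.

	It remains to specify the intersection of $I$ with $V_Z=\{X:X\cap B=Z\}$, for each $Z\subseteq B$ with $|Z|\le2\beta r$. We do this in order of increasing $|Z|$. The set $V_Z$ induces a copy of $J(n',r')$, where $n'=n-|B|\ge(1-2\beta)n$ and $r'=r-|Z|\ge(1-2\beta)r$.

	Let $G_Z$ be the set of vertices in $V_Z-E$ that have no lower neighbour in $I$. This set is determined by the information already given. Members of $I$ have no neighbours in $I$, so $I\cap V_Z\subseteq G_Z$. Moreover, each vertex in $G_Z$ has at most $K\le(r')^{3/4}$ neighbours in $I$, since it is not exceptional. By Lemma~\ref{tradeoff}, the logarithm of the number of choices for $I\cap V_Z$ is at most
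	\[\frac{|V_Z|}{n'-r'+1}\bigl(\mu(n',r')+o(1)\bigr)\le\frac{|V_Z|}{n}\cdot\frac{\mu(n,r)+o(1)}{(1-2\beta)^2}.\]
	The sets $V_Z$ are disjoint, so summing over $Z$ and letting $\beta$ tend to $0$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sparse}]
	The lower bound follows from \eqref{eq:GS} and Lemma~\ref{nibble}, because $\Lambda=o(1)$ when $r>(\ln n)^3$.

	For the upper bound, we may pass to a subsequence on which $r/(\ln n)^2$ tends to a limit in $[0,\infty]$. If the limit is $0$ or $\infty$, then Lemma~\ref{estimates} and \eqref{eq:theta} show that $\Lambda$ tends to $\infty$ or $0$ respectively, and the bound follows from Corollary~\ref{sum}. Otherwise $\Lambda\sim(\ln n)^2/(2r)$, and it follows from Lemma~\ref{sweep}.
\end{proof}

\section{Matroids}

We now pass from sparse paving matroids to all matroids. Describing a matroid one truncation at a time is an idea from~\cite{PvdP17}, and large hyperplanes are treated separately in~\cite{HPvdP}.

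\begin{theorem}\label{reduction}
	$m(n,r)\le m(n,r-1)\,s(n,r)\,(nr)^{4F/r}$ for all $3\le r\le n/2$.
\end{theorem}
\begin{proof}
	Let $M$ be a rank-$r$ matroid on $[n]$. There are at most $m(n,r-1)$ choices for its truncation to rank $r-1$. The truncation determines the independent sets of size at most $r-1$, and hence the closure of each set of size $r-2$.

	Call a hyperplane of $M$ \emph{essential} if it contains an $r$-element circuit. An $r$-set is dependent if and only if it has a dependent face or lies in an essential hyperplane, so it suffices to describe these hyperplanes. In each essential hyperplane $W$, extend an $r$-element circuit to a maximal set $Z_W\subseteq W$ whose $(r-1)$-subsets are all independent. By maximality, $W$ is the union of the closures of the $(r-2)$-subsets of $Z_W$. So it suffices to describe the sets $Z_W$. No face lies in two of them, since an independent face spans a unique hyperplane.

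	The sets $Z_W$ of size $r$ form a stable set of $J(n,r)$, for which there are at most $s(n,r)$ choices. If $|Z_W|=r+k$ with $k\ge1$, choose a face $Y\subseteq Z_W$, and record the $k+1$ vertices $Y+x$ with $x\in Z_W-Y$. The vertices recorded for a given $W$ form a clique with union $Z_W$, and vertices recorded for different hyperplanes are nonadjacent. The set of all recorded vertices thus determines the remaining sets $Z_W$.

	A set of size $r+k$ contains $\binom{r+k}{r-1}\ge(k+1)r^2/4$ faces. Indeed, this holds when $k=1$, and increasing $k$ by one multiplies the left side by $\frac{r+k+1}{k+2}\ge\frac{k+2}{k+1}$. Therefore at most $\frac4{r^2}\binom n{r-1}=4F/r$ vertices are recorded. The number of choices for them is at most $(\e Nr/(4F))^{4F/r}\le(nr)^{4F/r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
	Since $m(n,r)\ge s(n,r)$, the lower bound is part of Theorem~\ref{sparse}. For the upper bound, let $F_k=\frac1k\binom n{k-1}$ and $w_k=F_k(1+(\ln n)^2/k)$. By Theorem~\ref{reduction}, Corollary~\ref{sum} and \eqref{eq:theta}, we have
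	\[\ln m(n,k)\le\ln m(n,k-1)+O(w_k)\]
	for $3\le k<r$. Moreover, $w_{k-1}/w_k\le2k/(n-k+2)\le4r/n$ for $3\le k\le r$. Using $m(n,2)\le(n+1)^n$ and summing a geometric series, we obtain
	\[\ln m(n,r-1)\le n\ln(n+1)+O(rw_r/n)=o(F).\]
	One more application of Theorem~\ref{reduction} gives $\ln m(n,r)\le\ln s(n,r)+O(F\cE)+o(F)$. The result now follows from Theorem~\ref{sparse} and Lemma~\ref{estimates}.
\end{proof}

\section{Perfect codes}

The Johnson graphs are the layers of the graph on $\bF_2^n$ in which vectors at Hamming distance $2$ are adjacent. In this graph, the sweep takes the following simple form.

\begin{lemma}\label{lex}
	Let $V\subseteq\bF_2^n$ be nonempty, and let $k$ be a positive integer. Let $\mathcal{C}$ be a collection of stable subsets of $V$. Suppose that, for each $C\in\mathcal{C}$ and each $X\in V-C$, there are $k$ disjoint pairs $\{i,j\}$ of coordinates with $X+e_i+e_j\in C$. Then
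	\[\log_2|\mathcal{C}|\le n+(k+2)2^{-k}|V|.\]
\end{lemma}
\begin{proof}
	For $z\in\bF_2^n$, write $X\prec_zX'$ if $X+z$ precedes $X'+z$ lexicographically. Given $C\in\mathcal{C}$, let $E_z$ be the set of vectors in $V-C$ that have no $\prec_z$-earlier neighbour in $C$. Since $C$ is stable, a vector $X\in V$ belongs to $C$ if and only if $X\notin E_z$ and $X$ has no earlier neighbour in $C$. By induction along $\prec_z$, the pair $(z,E_z)$ determines $C$.

	Now choose $z$ uniformly at random. For $i<j$, we have $X\prec_zX+e_i+e_j$ exactly when $X_i=z_i$. The smaller members of $k$ disjoint pairs are distinct, so each $X\in V-C$ lies in $E_z$ with probability at most $2^{-k}$. Hence $|E_z|\le2^{-k}|V|$ for some $z$. There are at most $2^n(\e2^k)^{2^{-k}|V|}$ such pairs $(z,E_z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{perfect}]
	The lower bound is the theorem of~\cite{Vas}. For the upper bound, let $V$ be the set of even-weight vectors in $\bF_2^n$. Appending a parity bit to a perfect code of length $n-1$ gives a set $C\subseteq V$, from which the code can be recovered, such that every odd-weight vector is at distance $1$ from exactly one member of $C$. In particular, $C$ is stable.

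	Let $X\in V-C$. Applying this property to $X+e_i$, we see that for each $i$ there is exactly one $j\ne i$ with $X+e_i+e_j\in C$. The pairs $\{i,j\}$ obtained in this way partition $[n]$. Lemma~\ref{lex} with $k=n/2$ now gives
	\[\log_2P(n-1)\le n+(\tfrac n2+2)2^{n/2-1}\le n2^{n/2}.\qedhere\]
\end{proof}

\section{The rank of a typical matroid}

For $0\le r\le n$, let $L(n,r)=\ln(m(n,r)+1)$, and let $L_n=\max_rL(n,r)$. The lower bound \eqref{eq:GS} and the upper bound $\ln\sum_rm(n,r)=O(2^nn^{-3/2})$ from~\cite{BPvdP15} give
\begin{equation}\label{eq:Ln}
	L_n=\Theta(2^nn^{-3/2}).
\end{equation}
We also use the following inequality of Bansal, Pendavingh and van der Pol~\cite{BPvdP14}.

\begin{lemma}\label{shearer}
	$rL(n,r)\le nL(n-1,r-1)$ for all $1\le r\le n$.
\end{lemma}
\begin{proof}
	Let $\mathcal{B}$ be chosen uniformly from the empty family together with the families of bases of the rank-$r$ matroids on $[n]$. For each element $x$, the family $\{B-x:x\in B\in\mathcal{B}\}$ is either empty or the family of bases of a rank-$(r-1)$ matroid on $[n]-x$. Each $r$-set contains $r$ elements, so Shearer's inequality gives the result.
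\end{proof}

The inequality loses a little whenever the dominant rank is off-centre, and \eqref{eq:Ln} limits the total loss.

\begin{proof}[Proof of Theorem~\ref{rank}]
	Let $r_n$ be the largest $r$ for which $L(n,r)\ge(1-n^{-2})L_n$. By duality, $r_n\ge\lceil n/2\rceil$; let $d_n=r_n-\lceil n/2\rceil$. At most $(n+1)\e^{(1-n^{-2})L_n}$ matroids on $[n]$ have rank greater than $r_n$ or less than $n-r_n$. By \eqref{eq:Ln}, these form a vanishing proportion of all matroids on $[n]$.

	Lemma~\ref{shearer} gives $r_n(1-n^{-2})L_n\le nL_{n-1}$. Multiplying these inequalities and using \eqref{eq:Ln}, we find for all integers $1\le x<y$ that
	\begin{equation}\label{eq:budget}
		\sum_{x<n\le y}\ln\frac{2r_n}{n}\le\ln\frac{2^{y-x}L_x}{L_y}+O(1)=\frac32\ln\frac yx+O(1).
	\end{equation}
	Write $2r_n/n=1+(2d_n+\pi_n)/n$, where $\pi_n$ is $1$ for odd $n$ and $0$ for even $n$. Since $2r_n/n\le2$, each summand in \eqref{eq:budget} is at least $d_n/n$. Taking $y=2x$ gives $\sum_{x<n\le2x}d_n=O(x)$, and the first estimate follows by summing over dyadic intervals.

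	Each summand is also at least $(2\min\{d_n,1\}+\pi_n)/n-O(n^{-2})$. Taking $x=1$ in \eqref{eq:budget} therefore gives
	\[2\sum_{n\le y,\ d_n\ne0}\frac1n+\frac12\ln y\le\frac32\ln y+O(1),\]
	which is the second estimate.
\end{proof}

\end{document}
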